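\documentclass{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true, allcolors=red, linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hd}{\mathscr{H}^d}
\newcommand{\At}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\BWGL}{BWGL}
\DeclareMathOperator{\Lip}{Lip}

\title[$d$-TST for metric spaces]{A $d$-dimensional Analyst's Travelling Salesman Theorem for arbitrary metric spaces}
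\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jones' Travelling Salesman Theorem recovers the length of the shortest curve through a planar set, up to a constant, from a multi-scale sum of flatness coefficients. Work of Azzam--Schul, Villa and Hyde gives a $d$-dimensional version in $\R^n$. Bate, Hyde and Schul, who treated Ahlfors regular metric spaces, asked whether this theory carries over to metric spaces without regularity.

We prove such a theorem for every $d\geq 1$ and every compact metric space $X$. Let $\xi_X(B)$ measure the Gromov--Hausdorff distance from a ball $B$ to the balls of $d$-dimensional normed spaces. For $\gamma>3d+6$ we show that
\[ \diam(X)^d+\Hd(X)+\sum_B \xi_X(B)^\gamma r_B^d \sim \inf_\Sigma \Hd(\Sigma), \]
where $\Sigma$ ranges over the topologically stable $d$-surfaces containing $X$. Both sides are also comparable to the least energy of a continuous map of $[0,1]^d$ whose image contains $X$. No doubling, regularity or ambient structure is assumed, and the constants depend only on $d$ and $\gamma$.
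\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Analyst's Travelling Salesman Theorem}
For a set $E\subseteq\R^n$ and a cube $Q$, let $\beta_E(Q)\ell(Q)$ be the radius of the thinnest tube about a line which contains $E\cap Q$. These numbers determine which sets lie in curves of finite length.

\begin{thm}[Jones \cite{Jon90}, Okikiolu \cite{Oki}]\label{t:Jones}
The shortest curve containing a bounded set $E\subseteq\R^n$ has length comparable to
\[ \diam E+\sum_{Q\ \mathrm{dyadic}}\beta_E(3Q)^2\ell(Q). \]
\end{thm}

The theorem has two halves: a curve of finite length is flat at most locations and scales, and a set which is flat often enough can be completed to such a curve. Schul \cite{Sch07} extended it to Hilbert space. For curves in Banach spaces see Badger and McCurdy \cite{BM}, and for curves in metric spaces see Hahlomaa \cite{Hah} and G.~C.~David and Schul \cite{DSch}.

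\subsection{For sets of dimension larger than 1}
When $d\geq2$, one has to decide both how to measure flatness and which surfaces should replace curves.

\bigbreak
\noindent\textbf{Subsets of Euclidean space.} For Ahlfors regular sets, the answer is the theory of uniform rectifiability of David and Semmes \cite{DS91,DS93}. One of its central results characterizes uniform rectifiability by the \emph{bilateral weak geometric lemma} (BWGL), a packing condition on the cubes where the set is far from every $d$-plane in Hausdorff distance. Azzam and Schul \cite{AS18} removed the upper regularity. For a cube $Q_0$ of a lower content regular set, and suitable $\beta$-numbers, they proved
\begin{equation}\label{e:AS}
\ell(Q_0)^d+\sum_{Q\subseteq Q_0}\beta(Q)^2\ell(Q)^d\sim \Hd(Q_0)+\sum_{\substack{Q\subseteq Q_0\\ Q\text{ not bilaterally flat}}}\ell(Q)^d.
\end{equation}
Villa \cite{Vil} identified this quantity with the area of a surface containing $Q_0$ which is topologically stable in the sense of David \cite{Dav04}. Hyde \cite{Hyd20} then introduced $\beta$-numbers for which the last statement holds for general subsets of $\R^n$, and he extended \eqref{e:AS} to Hilbert space in \cite{Hyd21}.

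\bigbreak
\noindent\textbf{Metric spaces.} Here the quantitative theory has been confined to the Ahlfors regular case. G.~C.~David \cite{GCD} proved that closed, oriented, linearly locally contractible $d$-manifolds are uniformly rectifiable if they are Ahlfors $d$-regular. For such manifolds with merely finite measure, Basso, Marti and Wenger \cite{BMW} obtained qualitative rectifiability. The result closest to ours is the following.

\begin{thm}[Bate, Hyde, Schul \cite{BHS}]
An Ahlfors $d$-regular metric space is uniformly rectifiable if and only if it satisfies the BWGL, with flatness measured by Gromov--Hausdorff distance to $d$-dimensional normed spaces.
\end{thm}

In the introduction to \cite{BHS} the authors ask whether the Euclidean results which do not assume Ahlfors regularity, among them \cite{AS18,Vil,Hyd20}, can be transported to metric spaces. This is the question we address.

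\subsection{Main Results}
Throughout, $d\geq1$ is an integer and $X$ is a compact metric space with more than one point. We regard $X$ as a subset of $\ell^\infty$ and write $\|p-q\|$ for the distance. We give $\R^d$ the maximum norm $|\cdot|$. Our coefficient is a minor variant of the one in \cite{BHS}.

\begin{defn}
Let $x\in X$ and $r>0$. An \emph{$\e$-chart} for $B(x,r)$ is a map $\psi\colon B_V(r)\to X$, where $B_V(r)$ is the closed ball of radius $r$ about $0$ in a $d$-dimensional normed space $V$, such that $\psi(0)=x$,
\[ \big|\,\|\psi(v)-\psi(v')\|-\|v-v'\|_V\big|\leq\e r\quad\text{for all } v,v', \]
and each point of $X\cap B(x,r)$ is within $\e r$ of some $\psi(v)$. We let $\xi_X(B(x,r))$ be the infimum of the $\e$ for which an $\e$-chart exists. Note that $\xi_X\leq2$.
\end{defn}

For each $k\in\Z$ with $2^{-k}\leq\diam X$, fix a maximal $2^{-k}$-separated set $X_k\subseteq X$. Let $\mathscr{G}$ be the family of all balls $B(x,10\cdot2^{-k})$ with $x\in X_k$. Put
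\[ \BWGL(X,\e)=\sum_{\substack{B\in\mathscr{G}\\ \xi_X(B)\geq\e}}r_B^d,\qquad
J_\gamma(X)=\diam(X)^d+\Hd(X)+\sum_{B\in\mathscr{G}}\xi_X(B)^\gamma r_B^d. \]

We use two kinds of surfaces. The condition of David and Villa involves deformations of the ambient $\R^n$. Our intrinsic substitute is based on Alexandroff's notion of an essential map.

\begin{defn}\label{d:stable}
Let $K$ be compact and $\phi\colon K\to\R^d$ continuous. We say $K$ \emph{spans} a cube $W$ (via $\phi$) if $W\subseteq\phi'(K)$ for every continuous $\phi'\colon K\to\R^d$ which agrees with $\phi$ outside $\phi^{-1}(\operatorname{int}W)$. A set has \emph{width at least $s$} if some compact subset of it spans a cube of side $s$ via a $1$-Lipschitz map. For $0<c\leq1$, a compact metric space $\Sigma$ is a \emph{$c$-stable $d$-surface} if $\Sigma\cap B(x,r)$ has width at least $cr$ whenever $x\in\Sigma$ and $0<r\leq\diam\Sigma$.
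\end{defn}

Every continuum is a $\frac12$-stable $1$-surface. For higher dimensional examples see Corollary \ref{c:manifold}. The second kind of surface is parametrized.

\begin{defn}
The \emph{energy} of a continuous map $f$ from $[0,1]^d$ to a metric space is
\[ \En(f)=\int_{[0,1]^d}f^*(y)^d\,dy,\qquad\text{where } f^*(y)=\sup_{y'\neq y}\frac{\|f(y)-f(y')\|}{|y-y'|}. \]
\end{defn}

The function $f^*$ is a gradient in the sense of Haj{\l}asz \cite{Haj}, and it plays the part of the weight in the parametrizations of \cite{DS91}. Clearly $\En(f)\leq\Lip(f)^d$. When $d=1$, the energy is at least the length, with equality at constant speed.

Our first result says that subsets of either kind of surface are usually flat.

\begin{thm}\label{Thm1}
Let $0<\e\leq1$. If $X$ is contained in a $c$-stable $d$-surface $\Sigma$, then
\begin{equation}\label{e:Thm1}
\diam(X)^d+\Hd(X)+\e^{3d+6}\BWGL(X,\e)\lesssim_{c,d}\Hd(\Sigma).
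\end{equation}
If instead $X\subseteq f([0,1]^d)$ for a continuous map $f$, then the left hand side of \eqref{e:Thm1} is at most $C(d)\En(f)$.
\end{thm}

The second result constructs the surfaces.

\begin{thm}\label{Thm2}
There are $\e_0,c_0>0$, depending only on $d$, with the following property. Suppose that $H=\Hd(X)+\BWGL(X,\e_0)$ is finite.
\begin{enumerate}
\item $X$ embeds isometrically in a $c_0$-stable $d$-surface $\Sigma$ with $\Hd(\Sigma)\lesssim_d H$.
\item For every Banach space $Y$ containing $X$ isometrically, there is a continuous $f\colon[0,1]^d\to Y$ with $X\subseteq f([0,1]^d)$ and $\En(f)\lesssim_d H$.
\end{enumerate}
\end{thm}

Summing \eqref{e:Thm1} over dyadic values of $\e$, and using $\BWGL(X,\e_0)\leq\e_0^{-\gamma}J_\gamma(X)$, we obtain the Travelling Salesman Theorem.

\begin{thm}\label{t:TST}
Let $d\geq1$ and $\gamma>3d+6$. For every compact metric space $X$,
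\[ J_\gamma(X)\sim\Hd(X)+\BWGL(X,\e_0)\sim\inf_\Sigma\Hd(\Sigma)\sim\inf_f\En(f), \]
with constants depending only on $d$ and $\gamma$. Here $\Sigma$ ranges over the $c_0$-stable $d$-surfaces containing $X$, and $f$ over the continuous maps of $[0,1]^d$ whose image contains $X$.
\end{thm}

We record two consequences. Neither part of the first is apparent from the definition of $J_\gamma$.

\begin{cor}\label{c:Lip}
Let $\gamma>3d+6$.
\begin{enumerate}
\item If $g$ is a non-constant Lipschitz map from a closed subset $X'\subseteq X$ to any metric space, then $J_\gamma(g(X'))\lesssim_{d,\gamma}\Lip(g)^dJ_\gamma(X)$.
\item $J_\gamma(X)\sim_{d,\gamma}\sup J_\gamma(F)$, the supremum being over finite sets $F\subseteq X$.
\end{enumerate}
\end{cor}

Recall that $X$ is \emph{linearly locally contractible} if, for some $\Lambda$, each ball of radius $r<\diam(X)/\Lambda$ contracts inside the concentric ball of radius $\Lambda r$. The next statement is a $d$-dimensional form of the fact that a continuum of finite length is a rectifiable curve.

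\begin{cor}\label{c:manifold}
Let $\gamma>3d+6$, and let $X$ be a $c$-stable $d$-surface with $\Hd(X)<\infty$. Then $J_\gamma(X)\sim_{c,d,\gamma}\Hd(X)$, and $X$ is covered by a map $f\colon[0,1]^d\to\ell^\infty$ with $\En(f)\lesssim_{c,d}\Hd(X)$. Every closed, connected, oriented topological $d$-manifold with a doubling, linearly locally contractible metric is $c$-stable, with $c$ depending only on $d$ and the constants in these two conditions.
\end{cor}

\begin{rem}
The sum $J_\gamma$ is the metric counterpart of the right hand side of \eqref{e:AS}, and its coefficients are bilateral. The term $\Hd(X)$ vanishes for finite sets, so Corollary \ref{c:Lip}(2) gives a criterion in terms of flatness alone. It cannot simply be deleted. Give $\R^d/\Z^d$ the metric $t\log\log(100/t)$, where $t$ is the usual distance. Then $\Hd=\infty$, while the balls at level $k\gg1$ have $\xi_X\lesssim1/k$ and $\sum r_B^d\lesssim(\log k)^d$, so the sum converges for every $\gamma>1$. We do not claim that the range of $\gamma$ is sharp, and for $d\geq2$ we do not claim that $f$ can be taken Lipschitz.
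\end{rem}

We compare every quantity in Theorem \ref{t:TST} with the cost of an \emph{atlas}, a family of Lipschitz pieces which approximates $X$ at all scales. There are two main steps.

Proposition \ref{p:stable} produces an atlas from topological stability. The use of topological non-degeneracy to find Lipschitz pieces goes back to David \cite{Dav88}; see also \cite{GCD}. To do without upper regularity, we first merge the balls of a cover wherever they are too crowded.

Proposition \ref{p:bilip} replaces Lipschitz pieces by uniformly bi-Lipschitz ones. In contrast with the decompositions of Jones \cite{Jon88} and Schul \cite{Sch09}, the part where the map degenerates may not be thrown away. We exchange one coordinate at a time for a distance function, using partitions of curves in the spirit of \cite{Oki}.

We also use a Reifenberg iteration \cite{Rei}, a form of the quantitative metric differentiation of Azzam and Schul \cite{AS14}, and the farthest insertion rule familiar from the classical travelling salesman problem. We prove what we need of each.

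\section{Preliminaries}

\subsection{Notation}
We write $a\lesssim b$ if $a\leq Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. Constants depend only on $d$ unless we say otherwise. Cubes in $\R^d$ are closed and parallel to the axes. A cube $W$ has side $\ell(W)$, volume $|W|$ and concentric dilates $\lambda W$. The measure $\Hd$ is defined using $d$-th powers of diameters. A set is $s$-separated if its points are at mutual distance at least $s$.

The symbol $B(x,r)$ always means the closed ball \emph{of $\ell^\infty$}. A ball $D$ has centre $x_D$ and radius $r_D$. We put $R=\diam X$.

Lipschitz maps into $\ell^\infty$ or $\R^d$ extend from any subset of a metric space with the same constant, by McShane's formula in each coordinate. Lipschitz maps from a subset of $\R^d$ into any Banach space extend to $\R^d$ at the expense of a factor $C(d)$ \cite{JLS}.

\subsection{Spanning sets}

\begin{lem}\label{l:span}
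Let $K$ be compact and $\phi\colon K\to\R^d$ continuous.
\begin{enumerate}
\item $K$ fails to span $W$ if and only if there is a continuous map $\phi^{-1}(W)\to\partial W$ which equals $\phi$ on $\phi^{-1}(\partial W)$.
\item Suppose $K$ spans $W$ and $W'\subseteq W$ is a cube. If $\phi^{-1}(W')$ is split into finitely many disjoint compact sets, then one of them spans $W'$.
\item If a set of width at least $s$ is covered by sets $U_i$, then $\sum\diam(U_i)^d\geq s^d$.
\item Let $G\colon[-s,s]^d\to\ell^\infty$ be continuous. If $|\phi(G(v))-v|\leq s/4$ for all $v$, where $\phi$ is $L$-Lipschitz, then the image of $G$ has width at least $s/(2L)$.
\end{enumerate}
\end{lem}

\begin{proof}
If a map $\phi'$ as in Definition \ref{d:stable} omits a point of $W$, then it omits an interior point, and we compose with radial projection from that point onto $\partial W$. Conversely, a map as in (1) extends by $\phi$ to a map omitting $\operatorname{int}W$. This proves (1). In (2), $K$ spans $W'$ directly from the definition. If no part did, the maps given by (1) would combine to a contradiction. Item (3) holds because the sets $\phi(U_i\cap K)$ cover the cube.

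For (4), let $W=[-s/4,s/4]^d$. Any admissible $\phi'$ satisfies $\phi'\circ G=\phi\circ G$ on the boundary of $[-s,s]^d$, and there the linear homotopy to the identity avoids $W$. So $\phi'\circ G$ covers $W$ by degree theory. Now divide $\phi$ by $L$.
\end{proof}

In particular, every ball $D$ of $\ell^\infty$ has width at least $r_D/2$.

\subsection{Atlases}

\begin{defn}
A \emph{patch of size $r$} is a non-empty compact set $A\subseteq\ell^\infty$, together with a map $w$ from $A$ into a cube of side $r$, such that
\[ \|p-q\|\leq|w(p)-w(q)|\quad\text{for all }p,q\in A. \]
It is an \emph{$L$-patch} if $w$ is also $L$-Lipschitz. An \emph{atlas of height $h$} for a set $E$ is a countable family of patches $A_i$, of sizes $r_i$, such that
\begin{equation}\label{e:atlas}
\text{for all }x\in E\text{ and }0<s\leq h,\text{ some $i$ satisfies }r_i\geq s\text{ and }\dist(x,A_i)\leq s.
\end{equation}
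Its \emph{cost} is $\sum r_i^d$, and it is \emph{internal} if each $A_i\subseteq E$. We let $\At(X)$ be the infimum of the costs of atlases of height $\diam X$ for $X$.
\end{defn}

Thus a patch is a compact subset of a $1$-Lipschitz image of a cube. We are free to increase its size. If \eqref{e:atlas} holds only with $\dist(x,A_i)\leq Cs$, then multiplying all sizes by $C$ gives an atlas of height $Ch$. In particular, we may replace each patch $A_i$ of an atlas by an atlas of height $r_i$ for $A_i$, provided we double the sizes. Since Lipschitz maps extend to $\ell^\infty$,
\begin{equation}\label{e:mono}
\At(g(X'))\leq\Lip(g)^d\At(X)\quad\text{for closed }X'\subseteq X\text{ and Lipschitz } g\colon X'\to\ell^\infty.
\end{equation}
So $\At(X)$ does not depend on the embedding of $X$.

\begin{lem}\label{l:select}
Suppose we are given finitely many triples $(p_\alpha,y_\alpha,h_\alpha)$, with $p_\alpha\in\ell^\infty$, $y_\alpha$ in a fixed cube of side $r$, and $h_\alpha\geq0$, such that
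\[ \|p_\alpha-p_\beta\|\leq|y_\alpha-y_\beta|+h_\alpha+h_\beta. \]
Then some of the $p_\alpha$ form a patch $A$ of size $2r$, with $w(p_\alpha)=2y_\alpha$, such that $\dist(p_\alpha,A)\leq4h_\alpha$ for every $\alpha$.
\end{lem}

\begin{proof}
Go through the indices in order of non-decreasing $h_\alpha$, keeping $p_\alpha$ if it is at distance greater than $4h_\alpha$ from all points kept so far. Two kept points satisfy $h_\alpha+h_\beta\leq\frac12\|p_\alpha-p_\beta\|$.
\end{proof}

\begin{lem}\label{l:limit}
Suppose that, for each $\delta>0$, some $\delta$-dense subset of $X$ has an internal atlas of height $R$ and cost at most $S<\infty$. Then so does $X$. If the given atlases consist of $L$-patches, then so does the atlas for $X$.
\end{lem}

\begin{proof}
Take $\delta=1/n$. List the patches $A_i^n$ by non-increasing size $r_i^n$, padding finite lists with points of size zero. Translate so that $w_i^n$ takes values in $[0,r_i^n]^d$. Along a subsequence, for every $i$, we have $r_i^n\to r_i$ and the closed graph of $w_i^n$ converges in the Hausdorff metric to a compact set $\Gamma_i\subseteq X\times[0,r_i]^d$. The defining inequalities pass to $\Gamma_i$. So, when $r_i>0$, the projection $A_i$ of $\Gamma_i$ to $X$ is a patch (or $L$-patch), with $w_i$ any selection from $\Gamma_i$. Also $\sum r_i^d\leq S$.

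Given $x$ and $s$, take points $x_n\to x$ in the dense subsets, and indices $i_n$ as in \eqref{e:atlas}. Since $i_n\leq S/s^d$, some index occurs infinitely often, and it satisfies \eqref{e:atlas} for $x$.
\end{proof}

\section{Proof of Theorem \ref{Thm1}}

We bound $\At(X)$ from above by $\En(f)$ in Lemma \ref{l:energy} and by $\Hd(\Sigma)$ in Proposition \ref{p:stable}. We then bound the left hand side of \eqref{e:Thm1} by $\At(X)$ in Proposition \ref{p:count}.

\subsection{Maps of finite energy}

\begin{lem}\label{l:energy}
If $X\subseteq f([0,1]^d)$, then $\At(X)\leq2^{d+1}\En(f)$.
\end{lem}

\begin{proof}
Assume $\En(f)<\infty$, and embed the image of $f$ in $\ell^\infty$. The function $f^*$ is lower semicontinuous. For a dyadic cube $Q$, let $\lambda(Q)=\min_Qf^*$. Declare $[0,1]^d$ to be \emph{principal}. If $T$ is principal, so are the maximal dyadic cubes $T'\subseteq T$ with $\lambda(T')>2\lambda(T)$. For each principal $T$, the set
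\[ A_T=f\big(T\cap\{f^*\leq2\lambda(T)\}\big) \]
is a patch of size $r_T=2\lambda(T)\ell(T)$. For almost every $y$ we have $\sum_{T\ni y}\lambda(T)^d\leq2f^*(y)^d$. Hence $\sum r_T^d\leq2^{d+1}\En(f)$.

Fix $y$ and a nested sequence of dyadic cubes containing it, one from each generation. Let $T_0,T_1,\dots$ be the principal ones. The parent of $T_{n+1}$ contains a point of $T_n$ where $f^*\leq2\lambda(T_n)$, so
\[ \dist(f(y),A_{T_n})\leq4\lambda(T_n)\ell(T_{n+1})\leq r_{T_{n+1}}. \]
If $T_n$ is the last principal cube, the same reasoning shows that this distance is zero. If there is no last one, then $r_{T_n}\to0$. As $r_{T_0}\geq R$, for $0<s\leq R$ there is a last $n$ with $r_{T_n}\geq s$, and $A_{T_n}$ satisfies \eqref{e:atlas} for $f(y)$.
\end{proof}

\subsection{Stable surfaces}
We allow the stability to be provided in part by a family of balls. This extra generality will be used for Theorem \ref{Thm2}.

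\begin{prop}\label{p:stable}
Let $\mathscr{B}$ be a countable family of balls centred on $X$, and let $0<c\leq1$. Suppose that for all $x\in X$ and $0<r\leq R$,
\begin{equation}\label{e:hyp}
B(x,r)\cap\Big(X\cup\bigcup\{B\in\mathscr{B}:r_B\leq r\}\Big)\text{ has width at least }cr.
\end{equation}
Then $\At(X)\lesssim_c H$, where $H=\Hd(X)+\sum_{B\in\mathscr{B}}r_B^d$.
\end{prop}

In this subsection constants may depend on $c$. We have $H>0$ by Lemma \ref{l:span}(3), and we may assume $H<\infty$. Fix $0<\delta<R/2$. By a \emph{dyadic} number we mean an integer power of $2$.

Cover $X$ by finitely many balls centred on $X$, of radii at most $\delta/4$, with $\sum r_D^d\lesssim H$. The doubles of these balls contain every sufficiently small member of $\mathscr{B}$. Take these doubles, together with the finitely many other members of $\mathscr{B}$, and round all radii up to dyadic numbers. This gives a finite family $\mathscr{M}_0$ with $\sum_{\mathscr{M}_0}r_D^d\lesssim H$.

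We now run through the dyadic numbers $r\leq R$ in increasing order, starting at the least radius in $\mathscr{M}_0$, and maintain a family of \emph{live} balls. At stage $r$, we first make live the balls in $\mathscr{M}_0$ of radius $r$. Then, as long as there is $x\in X$ such that the live balls contained in $B(x,r)$ satisfy $\sum r_D^d\geq2r^d$, we replace these balls by $B(x,r)$. Let $\mathscr{L}_r$ be the live family at the end of the stage.

A replacement at stage $r$ lowers the sum of $r_D^d$ over the live balls by at least $r^d$. So the process ends, and if $\mathscr{M}$ is the family of all balls which are ever live, the measure
\[ \nu=\sum_{D\in\mathscr{M}}r_D^d\,\delta_{x_D}\quad\text{satisfies}\quad\nu(X)\leq2\sum_{D\in\mathscr{M}_0}r_D^d\lesssim H. \]
For dyadic $r\in[\delta,R]$, the construction gives the following.
\begin{enumerate}
\item[(a)] The balls of $\mathscr{L}_r$ are centred on $X$ and have radius at most $r$. Their union contains $X$ and each $B\in\mathscr{B}$ with $r_B\leq r$.
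\item[(b)] For each $x\in X$, the balls of $\mathscr{L}_r$ contained in $B(x,r)$ satisfy $\sum r_D^d<2r^d$.
\end{enumerate}

\begin{lem}\label{l:local}
For each $x\in X$ and dyadic $r\in[\delta,R]$, there is a non-empty finite set $F\subseteq X\cap B(x,2r)$ which has an internal atlas of height $r$ and cost $\lesssim\nu(F)$.
\end{lem}

\begin{proof}
Let $\ell_0=cr/12$, and let $\mathscr{L}$ consist of the balls of $\mathscr{L}_r$ which meet $B(x,r/2)$. If some $D\in\mathscr{L}$ has $r_D\geq\ell_0/2$, take $F=\{x_D\}$, as a single patch of size $r$. Otherwise, all balls of $\mathscr{L}$ lie in $B(x,r)$, so that
\begin{equation}\label{e:mass}
\sum_{D\in\mathscr{L}}r_D^d<2r^d.
\end{equation}
By \eqref{e:hyp} and (a), there are a compact set $K\subseteq B(x,r/4)\cap\bigcup\mathscr{L}$, a $1$-Lipschitz map $\phi\colon\ell^\infty\to\R^d$, and a cube $W_0$ of side $\ell_0$, such that $K$ spans $3W_0$.

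To each dyadic subcube $W$ of $W_0$ we assign a compact set $C_W\subseteq K\cap\phi^{-1}(3W)$ which spans $3W$. Let $C$ be the set assigned to the parent of $W$, or $C=K$ if $W=W_0$. Call two points of $C\cap\phi^{-1}(3W)$ equivalent if they are joined within this set by a chain with steps at most $\ell(W)$. There are finitely many classes, and they are compact. By Lemma \ref{l:span}(2) one of them spans $3W$, and we call it $C_W$.

Let $N=4\cdot21^d(12/c)^d$. We say a cube $W$ of side $\ell$ is
\begin{itemize}
\item \emph{terminal} if some $D\in\mathscr{L}$ with $r_D\geq\ell/2$ is within distance $\ell$ of $C_W$;
\item \emph{heavy} if $\sum\{r_D^d:D\in\mathscr{L},\ \phi(x_D)\in7W\}>N\ell^d$.
\end{itemize}
Let $\mathscr{T}$ be the family of cubes which are contained in no terminal or heavy cube. It contains $W_0$. It is finite, since all small enough cubes are terminal. The maximal cubes not in $\mathscr{T}$ tile $W_0$. By the Vitali covering lemma, applied to the cubes $7W$, and \eqref{e:mass}, the heavy ones have total volume at most $2\cdot21^dr^d/N=|W_0|/2$. So the family $\mathscr{F}$ of terminal ones has total volume at least $|W_0|/2$.

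For $W\in\mathscr{F}$, choose a ball $D_W$ which makes it terminal, and let $q_W$ be its centre. The parent of $W$ is not terminal, so
\[ \ell(W)/2\leq r_{D_W}<\ell(W),\qquad\dist(q_W,C_W)\leq2\ell(W),\qquad\phi(q_W)\in7W. \]
Each ball is therefore chosen a bounded number of times, and $F=\{q_W:W\in\mathscr{F}\}$ satisfies $\nu(F)\gtrsim r^d$. It remains to find an atlas for $F$ of cost $\lesssim r^d$.

\bigbreak
\noindent\textbf{Claim 1.} There is $1\leq\Lambda\lesssim1$ such that $\diam C_W\leq\Lambda\ell(W)$ for all $W\in\mathscr{T}$.
\medbreak

Let $\ell=\ell(W)$ and $p\in C_W$. The balls of $\mathscr{L}_r$ meeting $B(p,\ell)$ belong to $\mathscr{L}$ and have radius less than $\ell/2$. One of them contains $p$; let $x'$ be its centre. Applying \eqref{e:hyp} to $B(x',\ell/2)\subseteq B(p,\ell)$, and then (a) and Lemma \ref{l:span}(3), we see that the balls meeting $B(p,\ell)$ satisfy $\sum r_D^d\geq(c\ell/4)^d$. These balls lie in $B(p,2\ell)$, so $\phi$ maps their centres into $7W$. Since $W$ is not heavy, a $5\ell$-separated subset of $C_W$ has at most $N(4/c)^d$ points. Any two points of $C_W$ are joined by a chain in $C_W$ with steps at most $\ell$, and the claim follows.

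\medbreak
Call $W\in\mathscr{T}$ \emph{branching} if it touches a cube $W'\in\mathscr{T}$ of the same side $\ell$ with
\[ 2\ell<\dist(C_W,C_{W'})\leq8\Lambda\ell. \]

\noindent\textbf{Claim 2.} The branching cubes satisfy $\sum|W|\lesssim r^d$.
\medbreak

For $y\in\R^d$, let $S_y=\{x_D:D\in\mathscr{L},\ |\phi(x_D)-y|\leq r_D\}$. By \eqref{e:mass}, $\int\#S_y\,dy\lesssim r^d$. Let $M_y(s)$ be the largest cardinality of an $s$-separated subset of $S_y$.

Suppose $y\in W$, with $W,W'$ as above. Since $y\in3W\cap3W'$, each of $C_W$ and $C_{W'}$ contains a point of $\phi^{-1}(y)$. These points lie in balls of $\mathscr{L}$ of radius less than $\ell/2$. So $S_y$ contains two points $a,a'$ with $\ell\leq\|a-a'\|\leq11\Lambda\ell$. A $16\Lambda\ell$-separated set has at most one point within $\ell$ of $\{a,a'\}$. Removing that point and adding $a$ and $a'$ shows that $M_y(\ell)>M_y(16\Lambda\ell)$. The function $M_y$ is monotone, integer valued and at most $\#S_y$, so this happens for $\lesssim\#S_y$ of the side lengths $\ell=2^{-j}\ell_0$. Integrating in $y$ proves the claim.

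\medbreak
Let $T$ be $W_0$ or a branching cube. For $W\in\mathscr{F}$ with $W\subseteq T$, let $y_W$ be the centre of $W$. Let $h_T(W)$ be the side of the largest branching cube $T'$ with $W\subseteq T'\subsetneq T$, or $\ell(W)$ if there is none.

\bigbreak
\noindent\textbf{Claim 3.} If $W,W'\in\mathscr{F}$ lie in $T$, then
\[ \|q_W-q_{W'}\|\lesssim|y_W-y_{W'}|+h_T(W)+h_T(W'). \]

Let $\ell\leq\ell(T)$ be the least side length which is at least $|y_W-y_{W'}|$ and exceeds both $h_T(W)$ and $h_T(W')$. For each side length $\ell'\in[\ell,\ell(T)]$, the ancestors $P,P'$ of $W,W'$ of side $\ell'$ belong to $\mathscr{T}$ and coincide or touch. They are not branching if $\ell'<\ell(T)$. We claim that $\dist(C_P,C_{P'})\leq2\ell'$. This is trivial for $\ell'=\ell(T)$. If it holds for the parents, then Claim 1 gives $\dist(C_P,C_{P'})\leq4\ell'+4\Lambda\ell'\leq8\Lambda\ell'$, and this improves to $2\ell'$ because $P$ is not branching. Taking $\ell'=\ell$ gives $\|q_W-q_{W'}\|\leq6\Lambda\ell$, which proves Claim 3.

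\medbreak
For each such $T$ which contains a cube of $\mathscr{F}$, Lemma \ref{l:select} now gives a patch $A_T\subseteq F$ of size $C\ell(T)$, with $\dist(q_W,A_T)\leq Ch_T(W)$ for all $W\in\mathscr{F}$ inside $T$. We take $C$ large enough that $C\ell_0\geq r$. Add the patches $\{q_W\}$, of size $C\ell(W)$. By Claim 2 the total cost is $\lesssim r^d$. Let $W\in\mathscr{F}$ and $0<s\leq r$. If $C\ell(W)\geq s$, then $\{q_W\}$ satisfies \eqref{e:atlas} for $q_W$. Otherwise, take the smallest $T\supseteq W$ as above with $C\ell(T)\geq s$. Then $Ch_T(W)<s$, so $A_T$ satisfies \eqref{e:atlas}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:stable}]
Apply Lemma \ref{l:local} at any point, with a dyadic $r_1\in(R/2,R]$, to obtain $F_1$. Given $E_j=F_1\cup\dots\cup F_j$, let $x$ be a point of $X$ farthest from $E_j$, at distance $s_j$. Stop if $s_j\leq8\delta$. Otherwise, apply the lemma at $x$, with a dyadic $r_{j+1}\in(s_j/8,s_j/4]$, to obtain $F_{j+1}$. Then $\dist(F_{j+1},E_j)\geq s_j/2>4\delta$. So the $F_j$ are disjoint, and the process stops with an $8\delta$-dense set $E$. The atlases of the $F_j$ have total cost $\lesssim\sum\nu(F_j)\leq\nu(X)\lesssim H$.

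Let $p\in F_i$ and $0<s\leq R/9$. If $r_i\geq s$, a patch of size at least $s$ lies within $s$ of $p$. Otherwise, let $j+1$ be the first index with $r_{j+1}<s$. Then $\dist(p,E_j)\leq s_j<8s$, and the atlases of $F_1,\dots,F_j$ have height at least $s$. So a patch of size at least $s$ lies within $9s$ of $p$. After multiplying sizes by $9$, we have an internal atlas of height $R$ for $E$. Since $\delta$ was arbitrary, Lemma \ref{l:limit} finishes the proof.
\end{proof}

\subsection{From Lipschitz to bi-Lipschitz patches}
From now on, $L=402^d$.

\begin{prop}\label{p:bilip}
If $\At(X)<\infty$, then $X$ has an internal atlas of height $R$ and cost $\lesssim\At(X)$ consisting of $L$-patches.
\end{prop}

Say a patch has \emph{type $m$} if the first $m$ coordinates of $w$ are $402^m$-Lipschitz. Every patch has type $0$, and type $d$ means $L$-patch.

\begin{lem}\label{l:exchange}
Let $A$ be a finite patch of size $r$ and type $m<d$. Then $A$ has an internal atlas of height $r$ and cost $\lesssim r^d$ consisting of patches of type $m+1$.
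\end{lem}

\begin{proof}[Proof of Proposition \ref{p:bilip}]
Take an atlas $\{A_i\}$ for $X$ of cost at most $2\At(X)$, and a finite set $F\subseteq X$. For each $i$, apply Lemma \ref{l:select} to the triples $(p,w_i(a_p),\|p-a_p\|)$, where $p\in F$ and $a_p$ is a nearest point of $A_i$. The resulting patches, with sizes $4r_i$, form an internal atlas of height $R$ for $F$. Apply Lemma \ref{l:exchange} to every patch, $d$ times in succession, and then use Lemma \ref{l:limit}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:exchange}]
We may assume $r=1$ and $w(A)\subseteq[0,1]^d$. Write points of $\R^d$ as $(x,t)$, where $t$ is coordinate number $m+1$ and $x$ lists the others. Let $f_0\colon\R^d\to\ell^\infty$ be a $1$-Lipschitz extension of $w^{-1}$. Define
\[ f(x,t)=\big(f_0(x,t),\max(t-1,0)\big)\in\ell^\infty\oplus_\infty\R,\qquad(x,t)\in[0,1]^{d-1}\times[0,2], \]
and identify $A$ with $A\times\{0\}$. Then $f$ is $1$-Lipschitz and $f\circ w$ is the identity on $A$. For $J=[a,b]$, let $\chi(x,J)=\|f(x,b)-f(x,a)\|$. Note that $\chi(x,[0,2])\geq1$.

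\bigbreak
\noindent\textbf{Boxes.} Let $\sigma_n=2^{-n}$ for $n\geq0$. To each dyadic cube $I\subseteq[0,1]^{d-1}$ of side $\sigma_n/16$, with centre $x_I$, we assign a partition $\mathscr{P}_I$ of $[0,2]$ into finitely many closed intervals. (If $d=1$, there is one such $I$ for each $n$, a point of measure $1$.) The sets $T=I\times J$ with $J\in\mathscr{P}_I$ are the \emph{boxes of generation $n$}. They will satisfy
\begin{equation}\label{e:box}
\chi(x,J)\geq\tfrac{15}{16}\sigma_n\ \text{ for all }x\in I,\qquad\diam f(T)\leq5\sigma_n.
\end{equation}
Start with the partition for the parent of $I$, or with $\{[0,2]\}$ if $n=0$. Each of its intervals has $\chi(x_I,\cdot)\geq\sigma_n$. Cut each one into the largest possible number of intervals $J$ with $\chi(x_I,J)\geq\sigma_n$. No such $J$ can be cut again, so the arc $f(x_I,J)$ lies in the two open balls of radius $\sigma_n$ about its ends. The arc is connected, so its diameter is at most $4\sigma_n$. As $|x-x_I|\leq\sigma_n/32$ on $I$, \eqref{e:box} follows. Each box is tiled by its children in the next generation.

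\bigbreak
\noindent\textbf{Stopping time.} For a box $S=I_S\times[a_S,b_S]$, let $u_S(x,t)=\|f(x,t)-f(x_{I_S},a_S)\|$. For a box $T=I\times[a,b]$ of generation $n$, put
\[ \mu(T)=\int_I\chi(x,[a,b])\,dx\sim\sigma_n^d,\qquad U_S(T)=\int_I\big(u_S(x,b)-u_S(x,a)\big)\,dx. \]
Then $U_S$ is additive over children, $U_S\leq\mu$, and $U_S(S)\geq\frac34\mu(S)$. The last inequality holds because, for $S$ of generation $n$, the integrand is at least $\chi-\sigma_n/16$.

Every box of generation $0$ is a \emph{top}. A box is \emph{governed} by the top of latest generation among itself and its ancestors. A child $T$ of a box governed by $S$ is declared a top if $U_S(T)<\frac12\mu(T)$. So, if $S$ governs a box $T=I\times[a,b]$ of generation $n$, then $U_S(T)\geq\frac12\mu(T)$. The integrand of $U_S(T)$ varies by at most $\sigma_n/8$, so in this case
\begin{equation}\label{e:increase}
u_S(x,b)-u_S(x,a)\geq\sigma_n/4\quad\text{for all }x\in I.
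\end{equation}

Fix $n$, and consider only generations up to $n$. A top $S$ is tiled by the first tops $S'$ below it, together with the boxes $T$ of generation $n$ which it governs. Hence
\[ \tfrac34\mu(S)\leq U_S(S)\leq\tfrac12\sum_{S'}\mu(S')+\sum_T\mu(T). \]
The sum of $\mu$ over all boxes of generation $n$ is at most $2$, since $f$ is $1$-Lipschitz. Summing over $S$ and letting $n\to\infty$, we get $\sum_{\text{tops}}\mu(S)\leq8$.

Call $I\times J$ \emph{marked} if there is a top $I\times J'$ with $J'$ at most $4000$ places from $J$ in $\mathscr{P}_I$. Then
\begin{equation}\label{e:marked}
\sum_{T\text{ marked}}\mu(T)\lesssim1.
\end{equation}

\bigbreak
\noindent\textbf{The new patches.} For each $p\in A$, fix boxes $T_n(p)\ni w(p)$ of generation $n$, each a child of the one before. Let $T=I\times J$ be a marked box of generation $k$, governed by $S$, and write $u=u_S$. Let $Z_T=\{p\in A:T_k(p)=T\}$. For $p\in Z_T$, let $h(p)=\sigma_n$ for the least $n>k$ such that $T_n(p)$ is marked, and let $h(p)=0$ if there is no such $n$.

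\medbreak
\noindent\textbf{Claim.} Let $p\in Z_T$, $w(p)=(x,t)$ and $t'\in J$. Let $\Delta$ be the diameter of the arc traced by $f(x,\cdot)$ between $t$ and $t'$. Then
\[ \Delta\leq100|u(x,t)-u(x,t')|+800h(p). \]

Assume $\Delta>800h(p)$, and choose $n$ with $400\sigma_n<\Delta\leq800\sigma_n$. Then $n>k$ by \eqref{e:box}. Since $\sigma_n>h(p)$, none of $T_{k+1}(p),\dots,T_n(p)$ is marked. Write $T_n(p)=I'\times J_0$. Let $J_1,\dots,J_N$ be the intervals of $\mathscr{P}_{I'}$ strictly between $J_0$ and an interval containing $t'$, listed moving away from $J_0$. By \eqref{e:box}, $\Delta\leq5(N+2)\sigma_n$, so $N\geq79$.

If $j\leq\min(N,4000)$, then $I'\times J_j$ is a descendant of $T$. Its ancestor of any generation $n'\in(k,n]$ is at most $4000$ places from the unmarked box $T_{n'}(p)$, and so is not a top. Thus $I'\times J_j$ is governed by $S$, and \eqref{e:increase} applies to it. If $N\geq4000$, this would give $\Delta\geq1000\sigma_n$, which is false. So \eqref{e:increase} applies to all the $J_j$. Using \eqref{e:box} for the two end intervals,
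\[ |u(x,t)-u(x,t')|\geq(79/4-10)\sigma_n\geq\Delta/100. \]
This proves the claim.

\medbreak
If $p,q\in Z_T$, with $w(p)=(x,t)$ and $w(q)=(x',t')$, the claim gives
\[ \|p-q\|\leq\Delta+|x-x'|\leq100|u(w(p))-u(w(q))|+101|x-x'|+800h(p). \]
The function $u\circ w$ is the distance to a fixed point, so it is $1$-Lipschitz on $A$. When $Z_T\neq\emptyset$, apply Lemma \ref{l:select} to the triples $\big(p,\,201(x,u(w(p))),\,800h(p)\big)$. We obtain a patch $A_T\subseteq Z_T$ of type $m+1$, to which we may give the size $3200\sigma_k$, such that $\dist(p,A_T)\leq3200h(p)$ for $p\in Z_T$.

By \eqref{e:marked}, these patches have total cost $\lesssim1$. Given $p\in A$ and $0<s\leq1$, take the largest $k$ such that $T=T_k(p)$ is marked and $3200\sigma_k\geq s$. Then $3200h(p)<s$, so $A_T$ satisfies \eqref{e:atlas}.
\end{proof}

\subsection{Counting the non-flat balls}

\begin{prop}\label{p:count}
For $0<\e\leq1$,
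\[ R^d+\Hd(X)+\e^{3d+6}\BWGL(X,\e)\lesssim\At(X). \]
\end{prop}

We first treat a single patch.

\begin{lem}\label{l:patch}
There are $C$ and $N_0$, depending only on $d$, such that the following holds. Let $P$ be an $L$-patch of size $s$. For each $k$ with $2^{-k}\leq s$, let $Y_k\subseteq P$ be $2^{-k-1}$-separated. Then, for $N\geq N_0$,
\[ \sum_k2^{-kd}\,\#\{a\in Y_k:\xi_P(B(a,12\cdot2^{-k}))>C/N\}\lesssim N^{3d+6}s^d. \]
\end{lem}

\begin{proof}
Assume $s=1$ and $K=w(P)\subseteq[0,1]^d$. Extend $w^{-1}$ to a $1$-Lipschitz map $g\colon\R^d\to\ell^\infty$ which is constant outside $[-1,2]^d$. For $y,y',v\in\R^d$ and $0\leq\lambda\leq1$, put
\[ \rho(y,y')=\|g(y)-g(y')\|,\qquad\Omega(y,v,\lambda)=|\rho(y,y+\lambda v)-\lambda\rho(y,y+v)|. \]
Let $G(v)=|v|^{-2}\int\rho(y,y+v)^2\,dy$, so that $0\leq G\leq2\cdot3^d$. If $\rho_0,\rho_1,\rho_2\geq0$ and $\rho_0\leq\rho_1+\rho_2$, then for $0<\lambda<1$,
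\[ (\rho_1-\lambda\rho_0)^2\leq\frac{(\rho_1-\lambda\rho_0)^2}{\lambda}+\frac{(\rho_2-(1-\lambda)\rho_0)^2}{1-\lambda}\leq\frac{\rho_1^2}{\lambda}+\frac{\rho_2^2}{1-\lambda}-\rho_0^2. \]
Apply this to the distances between $y$, $y+\lambda v$ and $y+v$, and integrate, to get
\[ |v|^{-2}\int\Omega(y,v,\lambda)^2\,dy\leq\lambda G(\lambda v)+(1-\lambda)G((1-\lambda)v)-G(v). \]
The measure $|v|^{-d}dv$ is dilation invariant. So the integral of $G(\lambda v)-G(v)$ against it, over any annulus centred at $0$, is $\lesssim\log(1/\lambda)$. It follows that
\begin{equation}\label{e:Carleson}
\int_0^1\!\!\iint\Omega(y,v,\lambda)^2\,\frac{dy\,dv}{|v|^{d+2}}\,d\lambda\lesssim1.
\end{equation}

For $a\in Y_k$, let $r=2^{-k}$, $z=w(a)$ and $Q=\{y:|y-z|\leq100Lr\}$. For fixed $k$ the cubes $2Q$ have bounded overlap. Consider the conditions
\begin{enumerate}
\item[(i)] $\dist(y,K)\leq r/N$ for all $y\in Q$;
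\item[(ii)] $\Omega(y,v,\lambda)\leq r/N$ for all $y\in Q$, $|v|\leq Nr$ and $0\leq\lambda\leq1$.
\end{enumerate}
If (i) fails, then $2Q$ contains a cube of side $r/N$ on which $r/(2N)\leq\dist(\cdot,K)\leq101Lr$. A given point satisfies these inequalities for $\lesssim\log N$ values of $k$, and all such points lie in a cube of side $\lesssim1$. So the pairs $(k,a)$ failing (i) contribute $\lesssim N^d\log N$ to the sum.

The function $\Omega$ is $4$-Lipschitz in $y$ and in $v$, and $2|v|$-Lipschitz in $\lambda$. If (ii) fails, then $\Omega\geq r/(2N)$ on a subset of $2Q\times\{|v|\leq2Nr\}\times[0,1]$ of measure $\gtrsim(r/N)^{2d}N^{-2}$. Therefore
\[ r^d\lesssim N^{2d+4}r^{-d-2}\int_0^1\!\!\int_{|v|\leq2Nr}\int_{2Q}\Omega^2\,dy\,dv\,d\lambda. \]
The sum of $r^{-d-2}$ over dyadic $r\geq|v|/(2N)$ is $\lesssim N^{d+2}|v|^{-d-2}$. By \eqref{e:Carleson}, the pairs failing (ii) contribute $\lesssim N^{3d+6}$.

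Assume now that (i) and (ii) hold, with $N$ large. We construct a chart. Define a continuous, positively homogeneous function by
\[ n(v)=\frac{|v|}{Nr}\,\rho(z,z+\tilde v),\qquad\tilde v=Nr\frac{v}{|v|}. \]
If $y,y+v\in Q$, then (ii), applied to $\tilde v$ and $\lambda=|v|/(Nr)\lesssim1/N$, together with $|\rho(y,y+\tilde v)-\rho(z,z+\tilde v)|\leq2|y-z|$, gives
\begin{equation}\label{e:n}
|\rho(y,y+v)-n(v)|\lesssim r/N.
\end{equation}
By (i), $\rho(z,z+v)\geq r/L-2r/N$ when $|v|=r$. Hence $|v|/(2L)\leq n(v)\leq|v|$ for all $v$.

Let $V$ be $\R^d$ with the norm whose unit ball is the convex hull of $\{n\leq1\}\cup-\{n\leq1\}$. Then $|v|/(2L)\leq\|v\|_V\leq n(v)$. Let $v,v'\in B_V(12r)$. By Carath\'eodory's theorem,
\[ v'-v=\sum_{i=0}^dv_i,\qquad\text{with}\quad\sum_{i=0}^d\min\{n(v_i),n(-v_i)\}\leq\|v-v'\|_V. \]
The path from $z+v$ with steps $v_i$ stays within $72Lr$ of $z$, and so lies in $Q$. Apply \eqref{e:n} to each step, in the better direction, for an upper bound, and to $v'-v$ for a lower bound. This gives
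\[ \big|\rho(z+v,z+v')-\|v-v'\|_V\big|\lesssim r/N. \]
Let $\psi(v)$ be the image under $g$ of a point of $K$ nearest to $z+v$. Then $\psi(0)=a$, and by (i) the map $\psi$ distorts distances by $\lesssim r/N$. If $p\in P\cap B(a,12r)$, then $v=w(p)-z$ has $|v|\leq12Lr$. By \eqref{e:n}, $\|v\|_V-12r\lesssim r/N$. Shrinking $v$ slightly, we find a point of the image of $\psi$ at distance $\lesssim r/N$ from $p$. Thus $\xi_P(B(a,12r))\lesssim1/N$.
\end{proof}

A ball may meet arbitrarily many patches of an atlas. The next lemma removes this difficulty, and it is the reason that we need no doubling assumption here.

\begin{lem}\label{l:separate}
If $\At(X)<\infty$, there are numbers $R=s_1\geq s_2\geq\dots$ and $L$-patches $P_j\subseteq X$, with $\diam P_j\leq s_j/2$, such that $\sum s_j^d\lesssim\At(X)$ and, for $E_j=P_1\cup\dots\cup P_j$,
\[ \max_{x\in X}\dist(x,E_j)=s_{j+1},\qquad\dist(P_{j+1},E_j)\geq s_{j+1}/2. \]
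The list of patches ends at $P_j$ if $s_{j+1}=0$.
\end{lem}

\begin{proof}
Let $\{A_i\}$ be the atlas from Proposition \ref{p:bilip}. Let $x_1$ be arbitrary, and for $j>1$ let $x_j$ be a point of $X$ farthest from $E_{j-1}$. Choose $i=i(j)$ with $r_i\geq s_j/4$, and $a_j\in A_i$ with $\|a_j-x_j\|\leq s_j/4$. Put $P_j=A_i\cap B(a_j,s_j/4)$. Only the bound on the sum needs proof. If $j<j'$ and $i(j)=i(j')=i$, then $a_{j'}\notin P_j$, so $|w_i(a_j)-w_i(a_{j'})|>s_j/4$. Hence the cubes with centre $w_i(a_j)$ and side $s_j/4$, for $i(j)=i$, are disjoint. They lie in a cube of side $2r_i$. So $\sum s_j^d\leq8^d\sum r_i^d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:count}]
Assume $\At(X)<\infty$. Any atlas of height $R$ has a patch of size at least $R$. For $0<s\leq R$, the closed $s$-neighbourhoods of the patches with $r_i\geq s$ cover $X$, and each is covered by $\lesssim(r_i/s)^d$ sets of diameter $3s$. Thus $R^d+\Hd(X)\lesssim\At(X)$.

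Let $P_j$ be as in Lemma \ref{l:separate}, and fix $N\geq\max(N_0,10)$. For $r=2^{-k}\leq R$, call $P_j$ \emph{large} if $s_j>100r$, and \emph{medium} if $r/N<s_j\leq100r$. Every point of $X$ is within $r/N$ of a large or medium patch. Distinct large patches are more than $50r$ apart, and medium patches have diameter at most $50r$. A subset of an $L$-patch of diameter at most $50r$ is covered by $\lesssim1$ sets of diameter $r/2$, so only $\lesssim1$ points of $X_k$ lie within $r/N$ of it.

Consider first the $x\in X_k$ for which $B(x,11r)$ meets a medium patch. Cover each medium patch by $\lesssim1$ balls of radius $r$. Each of the concentric balls of radius $13r$ meets at most one large patch. Our point $x$ is within $r/N$ either of a medium patch, or of the part of a large patch inside one of these balls. So the number of such $x$ is at most a constant times the number of medium patches. The sum of $r^d$ over these $x$, and over all $k$, is
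\[ \lesssim\sum_j\sum_{2^{-k}<Ns_j}2^{-kd}\lesssim N^d\At(X). \]

For any other $x\in X_k$, all of $X\cap B(x,10r)$ is within $r/N$ of a single large patch $P_j$. Choose $a\in P_j$ with $\|a-x\|\leq r/N$; for fixed $k$, the points so chosen are $r/2$-separated. Take a chart for $P_j$ in $B(a,12r)$, restrict it to $B_V(10r)$, and change its value at $0$ to $x$. This shows that
\[ \xi_X(B(x,10r))\lesssim\xi_{P_j}(B(a,12r))+1/N. \]
Choose $N\sim1/\e$ large enough that $\xi_X(B(x,10r))\geq\e$ forces $\xi_{P_j}(B(a,12r))>C/N$. Each $P_j$ is an $L$-patch of size $Ls_j$. By Lemma \ref{l:patch}, these balls contribute $\lesssim N^{3d+6}\sum s_j^d$ to $\BWGL(X,\e)$.
\end{proof}

If $X\subseteq\Sigma$, then \eqref{e:mono} and Proposition \ref{p:stable}, with $\mathscr{B}=\emptyset$, give $\At(X)\leq\At(\Sigma)\lesssim_c\Hd(\Sigma)$. Together with Lemma \ref{l:energy} and Proposition \ref{p:count}, this proves Theorem \ref{Thm1}.

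\section{Proof of Theorem \ref{Thm2}}

\subsection{Constructing an atlas}
We show that $X$ becomes stable once its non-flat balls are filled in.

\begin{lem}\label{l:Reif}
There is $\e_0=\e_0(d)>0$ such that \eqref{e:hyp} holds with $c=1/(80d)$ and $\mathscr{B}=\{B\in\mathscr{G}:\xi_X(B)\geq\e_0\}$.
\end{lem}

\begin{proof}
Fix the constants
\[ C_1=60d,\quad N=41^d,\quad M=(2C_1+1)^N,\quad\tau=\frac{1}{300dC_1N},\quad\kappa=\frac\tau M,\quad\e_0=\frac{\kappa}{20M}. \]
Let $\sigma=2^{-j}\leq R$, and call $z\in X_j$ \emph{flat} if $B(z,10\sigma)\notin\mathscr{B}$. For flat $z$, take an $\e_0$-chart $\psi\colon B_V(10\sigma)\to X$, and put $\eta=10\e_0\sigma$. By comparing volumes in $V$, the ball $B(z,10\sigma)$ contains at most $N$ points of $X_j$.

Identify $V$ with $\R^d$ using an Auerbach basis, so that $|v|\leq\|v\|_V\leq d|v|$. Define $g_z\colon B_V(10\sigma)\to\ell^\infty$ and $\phi_z\colon\ell^\infty\to\R^d$ by their coordinates
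\[ (g_z)_i(v)=\inf_{v'}\big(\psi_i(v')+\|v-v'\|_V\big),\qquad(\phi_z)_i(p)=\inf_{v'}\big(v'_i+\|p-\psi(v')\|\big). \]
Both are $1$-Lipschitz, and
\begin{equation}\label{e:gphi}
\|g_z(v)-\psi(v)\|\leq\eta,\qquad|\phi_z(\psi(v))-v|\leq\eta.
\end{equation}
Extend $g_z$ to $V$ using the radial retraction onto $B_V(10\sigma)$, which is $2$-Lipschitz, and let $\pi_z=g_z\circ\phi_z$. A point $p\in B(z,3\sigma)$ is within $\dist(p,X)+\eta$ of some $\psi(v)$. So \eqref{e:gphi} gives
\begin{equation}\label{e:pi}
\dist(\pi_z(p),X)\leq\eta,\qquad\|\pi_z(p)-p\|\leq C_1\big(\dist(p,X)+\e_0\sigma\big).
\end{equation}
Let $\theta_z\colon\ell^\infty\to[0,1]$ be continuous, equal to $1$ when $p\in B(z,2\sigma)$ and $\dist(p,X)\leq\tau\sigma$, and equal to $0$ unless $p\in B(z,3\sigma)$ and $\dist(p,X)\leq2\tau\sigma$. Let $\Theta_j$ be the composition, in any order, of the maps
\[ p\mapsto p+\theta_z(p)\big(\pi_z(p)-p\big),\qquad z\in X_j\text{ flat}. \]

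\noindent\textbf{Claim.} For all $p$ we have $\|\Theta_j(p)-p\|\leq\sigma/(100d)$. If $\dist(p,X)\leq\kappa\sigma$, then either $\dist(\Theta_j(p),X)\leq\kappa\sigma/2$, or $p\in B(z,2\sigma)$ for some non-flat $z\in X_j$.
\medbreak

Follow $p$ through the composition, and call a step \emph{active} if $\theta_z\neq0$ at the current point. An active step moves the point by at most $3C_1\tau\sigma=\sigma/(100dN)$. Let $z_1$ correspond to the first active step. As long as at most $N$ active steps have occurred, the next one must have $z\in B(z_1,7\sigma)$. This ball contains at most $N$ points of $X_j$, so there are at most $N$ active steps in all. This proves the first assertion.

By \eqref{e:pi}, an active step multiplies $\max\{\dist(\cdot,X),\e_0\sigma\}$ by at most $2C_1+1$. If $\dist(p,X)\leq\kappa\sigma$, the point therefore stays within $\tau\sigma$ of $X$. Choose $z\in X_j$ with $\|p-z\|\leq(1+\kappa)\sigma$. If $z$ is flat, then $\theta_z=1$ at its step, after which the distance to $X$ is at most $\eta$. The final distance is then at most $M\eta=\kappa\sigma/2$. This proves the claim.

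\medbreak
Now let $x\in X$ and $0<r\leq R$. Choose $\sigma=2^{-k}\in(r/40,r/20]$, and $z\in X_k$ within $\sigma$ of $x$. If $z$ is not flat, then $B(z,10\sigma)\subseteq B(x,r)$ already has the required width. Otherwise, let $s=\sigma/d$, and define
\[ G=\lim_{j\to\infty}\Theta_j\circ\dots\circ\Theta_k\circ g_z\quad\text{on }[-s,s]^d\subseteq B_V(\sigma). \]
By the claim the limit is uniform and $\|G-g_z\|\leq s/50$. In particular, $G$ is continuous with image in $B(x,r)$.

Each point $g_z(v)$ starts within $\kappa\sigma$ of $X$. If the first alternative of the claim holds at every level, then $G(v)\in X$. Otherwise, at some level $j\geq k$ the point is within $2\cdot2^{-j}$ of a non-flat $z'\in X_j$. It moves by less than $2^{-j}$ from then on, so $G(v)\in B(z',10\cdot2^{-j})$, a ball of $\mathscr{B}$ of radius at most $r$. Thus the image of $G$ lies in the set in \eqref{e:hyp}. Finally, $|\phi_z(G(v))-v|\leq s/50+2\eta\leq s/4$ by \eqref{e:gphi}. By Lemma \ref{l:span}(4), the image has width at least $s/2\geq r/(80d)$.
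\end{proof}

By Lemma \ref{l:Reif} and Proposition \ref{p:stable},
\begin{equation}\label{e:AH}
\At(X)\lesssim H=\Hd(X)+\BWGL(X,\e_0).
\end{equation}
For the rest of this section, assume $H<\infty$. Let $\{A_i\}$ be the internal atlas of $L$-patches given by Proposition \ref{p:bilip}, so that $\sum r_i^d\lesssim H$. Since $\diam w_i(A_i)\leq LR$, we may assume that $r_i\leq LR$.

\subsection{Constructing \texorpdfstring{$\Sigma$}{Sigma}}
Let $Q_i$ be a cube of side $r_i$ containing $K_i=w_i(A_i)$, and let $g_i\colon Q_i\to\ell^\infty$ be a $1$-Lipschitz extension of $w_i^{-1}$. Embedding the quotient $Q_i/K_i$ in $\ell^\infty$, we obtain $e_i\colon Q_i\to\ell^\infty$ which vanishes on $K_i$ and satisfies
\[ \|e_i(y)-e_i(y')\|=\min\{|y-y'|,\ \dist(y,K_i)+\dist(y',K_i)\}. \]
The map $G_i=(g_i,e_i)$ into $\ell^\infty\oplus_\infty\ell^\infty$ is $1$-Lipschitz. Comparing $y$ and $y'$ with nearest points of $K_i$ gives
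\[ |y-y'|\leq L\|g_i(y)-g_i(y')\|+(L+1)\big(\dist(y,K_i)+\dist(y',K_i)\big), \]
so $G_i^{-1}$ is $3L$-Lipschitz. Identify $X$ with $X\times\{0\}$, and set
\[ \Sigma=X\cup\bigcup_iG_i(Q_i). \]
The set $G_i(Q_i)$ contains $A_i$ and has diameter at most $r_i$. Since $\sum r_i^d<\infty$, the set $\Sigma$ is compact. Also $\diam\Sigma\leq3LR$, and $\Hd(\Sigma)\leq\Hd(X)+\sum r_i^d\lesssim H$.

Let $p\in\Sigma$ and $0<r\leq\diam\Sigma$, and put $s=r/(3L)\leq R$. Either $p\in G_i(Q_i)$ with $r_i\geq s$, or $\dist(p,X)\leq s$. In both cases, by \eqref{e:atlas}, $p$ is within $2s$ of some $G_i(Q_i)$ with $r_i\geq s$. So $B(p,r)$ contains the image under $G_i$ of a cube of side $s$. By Lemma \ref{l:span}(4), this image has width at least $s/(12L)$. Hence $\Sigma$ is $c_0$-stable with $c_0=1/(36L^2)$, which proves Theorem \ref{Thm2}(1).

\subsection{Constructing \texorpdfstring{$f$}{f}}
Round the sizes $r_i$ up to dyadic numbers. Add a patch $A_0$ consisting of one point of $X$, with dyadic size $r_0\sim\max r_i$ such that $r_0\geq2r_i$ for all $i\neq0$. We still have $\sum r_i^d\lesssim H$. Let $g_i\colon[0,r_i]^d\to Y$ be $C$-Lipschitz maps whose images contain $A_i$.

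For $j\neq0$, choose an index $\pi(j)$ with $r_{\pi(j)}\geq2r_j$ and $\dist(A_j,A_{\pi(j)})\leq2r_j$. This is possible by \eqref{e:atlas} if $2r_j\leq R$, and otherwise we take $\pi(j)=0$. Then choose a dyadic cube $W_j\subseteq[0,r_{\pi(j)}]^d$ of side $r_j$ with $\dist(A_j,g_{\pi(j)}(W_j))\leq2r_j$.

\bigbreak
\noindent\textbf{The tree.} The \emph{nodes} are the pairs $(i,[0,r_i]^d)$ and the pairs $(\pi(j),W_j)$. For a node $v=(i,W)$, let $r_v=\ell(W)$, and let $b_v$ be the image under $g_i$ of the centre of $W$. The children of $v$ are of two kinds:
\begin{enumerate}
\item the nodes $(i,W')$ with $W'\subsetneq W$ maximal;
\item the nodes $(j,[0,r_j]^d)$ with $(\pi(j),W_j)=v$. Let $N_v$ be their number.
\end{enumerate}
This defines a tree with root $o=(0,[0,r_0]^d)$. Along any branch, $r_v$ is non-increasing and is at least halved in any two steps. For a child $v'$ of $v$ we have $\|b_{v'}-b_v\|\lesssim r_v$. With $m_v=(1+N_v)^{1/d}$,
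\begin{equation}\label{e:nodes}
\sum_vm_v^dr_v^d\leq3\sum_ir_i^d\lesssim H.
\end{equation}

\noindent\textbf{The domain.} We assign a cube $Q_v$ to each node, starting with $Q_o=[0,1]^d$. Given $Q_v$, with $v=(i,W)$, put $\lambda_v=m_vr_v/\ell(Q_v)$. Choose cubes $U_0,U_1,U_2\subseteq\frac12Q_v$ of side $\ell(Q_v)/20$, at least this distance from each other and from the complement of $\frac12Q_v$. View $U_0$ and $U_1$ as scaled copies of $W$. Give a child $(i,W')$ of the first kind the copy of $W'$ in $U_1$ as its \emph{cell}. Divide $U_2$ into $\lceil m_v\rceil^d$ equal cubes, and give distinct ones as cells to the children of the second kind. For each child $v'$, let $Q_{v'}$ be the cube concentric with its cell such that
\begin{equation}\label{e:slope}
r_{v'}/\ell(Q_{v'})=120\lambda_v.
\end{equation}
It lies in the middle third of the cell. The cells do not overlap, so the distance between two of these cubes is at least $\frac23$ of the distance between their centres.

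\bigbreak
\noindent\textbf{The map.} Let $h_v$ equal $0$ outside $\frac12Q_v$, equal the rescaled copy of $g_i|_W-b_v$ on $U_0$, and equal $b_{v'}-b_v$ on $Q_{v'}$ for each child $v'$. By the separation just noted, $h_v$ is $C\lambda_v$-Lipschitz where it is defined, and it is bounded by $Cr_v$. Extend it to $\R^d$ and compose with a radial retraction of $Y$, so that both bounds persist with a larger $C$. Define
\[ f=b_o+\sum_vh_v. \]
The terms of generation $n$ have disjoint supports and norms $\lesssim r_v\lesssim2^{-n/2}r_0$, and only finitely many $r_v$ exceed any given positive number. So the series converges uniformly and $f$ is continuous. On the cube $U_0$ of a node $(i,W)$ the sum telescopes, and $f(U_0)=g_i(W)$. The image of $f$ is compact and contains every $A_i$, so it contains $X$.

It remains to estimate $f^*$. Let $F_v$ be the sum of $h_u$ over $v$ and all its descendants $u$. Then $F_v$ vanishes outside $\frac12Q_v$, and $\|F_v\|\lesssim r_v$. For $y,y'\in[0,1]^d$,
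\[ f(y')-f(y)=\sum_{v:\,y\in Q_v}\big(h_v(y')-h_v(y)\big)+F_{v'}(y'), \]
where $v'$ is the first node whose cube contains $y'$ but not $y$. The last term is omitted if there is no such node. If this term is non-zero, then $|y-y'|\geq\ell(Q_{v'})/4$. By \eqref{e:slope}, its norm is then $\lesssim\lambda_v|y-y'|$, where $v$ is the parent of $v'$, and $y\in Q_v$. Therefore $f^*(y)\lesssim\sum_{Q_v\ni y}\lambda_v$. By \eqref{e:slope} again, $\lambda_v$ grows by a factor of at least $120$ in each generation. Hence $f^*(y)^d\lesssim\sum_{Q_v\ni y}\lambda_v^d$, and \eqref{e:nodes} gives
\[ \En(f)\lesssim\sum_v\lambda_v^d|Q_v|=\sum_vm_v^dr_v^d\lesssim H. \]
This proves Theorem \ref{Thm2}(2), and with it Theorem \ref{t:TST}.

\section{Proofs of Corollaries \ref{c:Lip} and \ref{c:manifold}}

\begin{proof}[Proof of Corollary \ref{c:Lip}]
By Proposition \ref{p:count} and \eqref{e:AH}, $J_\gamma\sim_\gamma\At$. So (1), and one inequality in (2), follow from \eqref{e:mono}. For the other, apply Proposition \ref{p:bilip} to finite $\delta$-dense subsets of $X$ of diameter $R$, and use Lemma \ref{l:limit}.
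\end{proof}

\begin{proof}[Proof of Corollary \ref{c:manifold}]
The first statement follows from Theorem \ref{Thm1}, with $\Sigma=X$, and Theorem \ref{Thm2}. For the second we use a theorem of Semmes \cite[Theorem 1.29(a)]{Sem}. If $X$ is a manifold as in the statement, there is $C$, depending only on $d$ and the doubling and contractibility constants, with the following property. For $x\in X$ and $0<r\leq R/C$, there is a $C/r$-Lipschitz map $\Phi\colon X\to S^d$ of non-zero degree which sends $X\setminus B(x,r)$ to the north pole.

Let $K\subseteq B(x,r)$ be the preimage of the closed southern hemisphere. Let $\phi\colon K\to\R^d$ be $\Phi$ followed by vertical projection, and let $W$ be a fixed cube in the open unit disc. Suppose $K$ does not span $W$. Lemma \ref{l:span}(1) then allows us to modify $\Phi$ on $\phi^{-1}(W)$, keeping its values over $W$, so that it is no longer surjective. Since $W$ is convex, the new map is homotopic to $\Phi$, which contradicts $\deg\Phi\neq0$. So $K$ spans $W$. Rescaling $\phi$, we see that $X\cap B(x,r)$ has width at least $\ell(W)r/C$. For $R/C<r\leq R$ we use the ball of radius $R/C$.
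\end{proof}

\end{document}
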